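\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\LL}{\mathbb L}
\newcommand{\XA}{\mathbb A}
\newcommand{\cS}{\mathcal S}
\newcommand{\load}{\operatorname{load}}
\newcommand{\sm}{\setminus}
\title{The Loebl--Koml\'os--S\'os Conjecture with the exact degree bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that there is an absolute constant $c>0$ such that, for large $k$, every $n$-vertex graph with at least $(\frac12+(\log k)^{-c})n$ vertices of degree at least $k$ contains each tree with $k$ edges. Both the degree bound $k$ and the constant $\frac12$ are best possible. This strengthens the approximate Loebl--Koml\'os--S\'os theorem of Hladk\'y, Koml\'os, Piguet, Simonovits, Stein and Szemer\'edi, which requires degree $(1+\alpha)k$. The proof is self-contained and does not use the regularity lemma.
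\end{abstract}

\section{Introduction}

This paper concerns the following conjecture on the median degree.

\begin{conjecture}[Loebl--Koml\'os--S\'os Conjecture \cite{EFLS}]\label{conj}
If at least half of the vertices of a graph have degree at least $k$, then the graph contains each tree with $k$ edges.
\end{conjecture}

The conjecture is known for paths \cite{BLW} and for trees of diameter at most five \cite{PS08}. For large dense graphs, where $k$ is linear in the number of vertices, it was proved approximately in \cite{AKS,PS12} and exactly in \cite{Zhao,Cooley,HP}. For arbitrary graphs and trees, the best result we know of has an error term in each of its two hypotheses.

\begin{theorem}[Hladk\'y, Koml\'os, Piguet, Simonovits, Stein and Szemer\'edi \cite{HKPSSS}]\label{thm:old}
Let $\alpha>0$ and let $k$ be large in terms of $\alpha$. An $n$-vertex graph in which at least $(\frac12+\alpha)n$ vertices have degree at least $(1+\alpha)k$ contains all trees on $k$ vertices.
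\end{theorem}

A version for skew trees is known for dense graphs \cite{KPR} and, through Pokrovskiy's hyperstability theorem, for trees of bounded degree \cite{Pok}. These results also need degree $(1+\alpha)k$. We remove the error term from the degree, and make the other error term explicit.

\begin{theorem}[Main result]\label{thm:main}
There is an absolute constant $C$ such that the following holds for all $\alpha\in(0,\frac1{10}]$ and $k\ge\exp(\alpha^{-C})$. Every $n$-vertex graph with at least $(\frac12+\alpha)n$ vertices of degree at least $k$ contains each tree with $k$ edges.
\end{theorem}

The graph $K_k$ shows that the degree cannot be lowered to $k-1$. To discuss the other hypothesis, let $r(k)$ be the supremum of the proportion of vertices of degree at least $k$, over all graphs that miss some tree with $k$ edges. Deleting from $K_{k+1}$ all edges inside a set of $\lceil\frac{k+1}2\rceil+1$ vertices destroys all paths with $k$ edges. Together with Theorem~\ref{thm:main}, this gives
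\[
\tfrac12-O(1/k)\ \le\ r(k)\ \le\ \tfrac12+(\log k)^{-1/C}
\]
for large $k$. Theorem~\ref{thm:old} does not bound $r(k)$. The Erd\H os--S\'os Conjecture, recently proved by GPT-6 Astra (see \cite{RS,Wood}), directly gives only $r(k)\le1-1/k$. We do not prove Conjecture~\ref{conj} itself, which corresponds to $\alpha=0$.

Several parts of our plan come from earlier work. Cutting the tree into shrubs, and locating them by a matching of Gallai--Edmonds type, goes back to \cite{AKS,PS12}. The parity condition on the cut, the random splitting of the host graph and the separate treatment of huge degrees follow \cite{HKPSSS}. Our weightings resemble the skew matchings of \cite{DPRS}. Postponing leaves and analysing near-extremal pieces is the route to the exact dense results \cite{Zhao,Cooley,HP}, and the distinction between many leaves and long bare paths is standard \cite{Kri}.

The main difference from \cite{HKPSSS} is that our shrubs are so small that they have few isomorphism types. We can then pack copies of them throughout the host graph \emph{before} embedding anything. This replaces the sparse decomposition, and is done in Section~\ref{sec:pack}. Section~\ref{sec:struct} finds the structure that guides the packing. Sections~\ref{sec:many} and~\ref{sec:few} treat trees with many and with few leaves.

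\section{Notation and preliminaries}

\subsection{General notation}

We write $v(F)$ and $e(F)$ for the numbers of vertices and edges of $F$, and $e(X,Y)$ for the number of ordered adjacent pairs in $X\times Y$. The notation $a\ll b$ means that $a\le b^{C'}$ for a sufficiently large absolute constant $C'$. In each hierarchy we choose every constant to be a fixed power of $\alpha$, up to rounding. The hypothesis on $k$ thus lets us assume that $1/\log k\ll a$ for every constant $a$ that occurs.

\emph{From now on, $G$ and $T$ form a counterexample to Theorem~\ref{thm:main}.} So $T$ has $k$ edges, $T\not\subseteq G$, and the set $\LL=\{v:\deg_G(v)\ge k\}$ has size at least $(\frac12+\alpha)v(G)$. We root $T$ at a non-leaf. Leaves can be added greedily at vertices of $\LL$, which gives the following.

\begin{fact}\label{fact:leaves}
There is no embedding into $G$ of $T$ minus a set of leaves in which the neighbours of the missing leaves are mapped to $\LL$.
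\end{fact}

\begin{lemma}\label{lem:greedy}
\begin{enumerate}[(i)]
\item If $X\subseteq\LL$ and $Y\subseteq V(G)\sm X$, then $e_G(X,Y)\le\frac k2(|X|+|Y|)$.
\item $T$ has more than $\alpha k/2$ non-leaves.
\end{enumerate}
\end{lemma}

\begin{proof}
If (i) fails, then the bipartite graph between $X$ and $Y$ has a subgraph of minimum degree at least $(k+1)/2$. Let $a\le(k+1)/2$ be the size of the smaller colour class of $T$. Re-root $T$ in this class and delete the leaves in the other class. Each remaining vertex of the other class has a child, so there are fewer than $a$ of them. Hence the remaining tree embeds greedily with the first class in $X$, contradicting Fact~\ref{fact:leaves}.

By (i), $2e(G[\LL])\ge k|\LL|-\frac k2v(G)\ge\alpha k\,v(G)$. So $G[\LL]$ has a subgraph of minimum degree at least $\alpha k/2$. It contains every tree on at most $\alpha k/2$ vertices, and (ii) follows from Fact~\ref{fact:leaves}.
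\end{proof}

\subsection{Frames}

We shall work in subgraphs of $G$ chosen to maximize a potential.

\begin{definition}[\bf Frame]
A \emph{frame} is a pair $(F,L)$, where $F$ is a subgraph of $G$ and $L\subseteq V(F)\cap\LL$. We write $S=V(F)\sm L$. A \emph{subframe} is a frame $(F',L')$ with $F'\subseteq F$ and $L'\subseteq L$. For $\lambda,\eps>0$ the \emph{potential} is
\[
\Phi_{\lambda,\eps}(F,L)=\lambda|L|-|S|-\frac1{\eps k}\sum_{v\in L}\max\{0,k-\deg_F(v)\}.
\]
A frame is \emph{$(\lambda,\eps)$-optimal} if no subframe has larger potential, or equal potential and fewer edges.
\end{definition}

Every frame has an optimal subframe whose potential is at least as large.

\begin{lemma}\label{lem:frame}
A $(\lambda,\eps)$-optimal frame $(F,L)$ has the following properties.
\begin{enumerate}[(i)]
\item Every edge has an end in $L$ whose degree is at most $k$. In particular $S$ is independent and $e(F)\le k\,v(F)$.
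\item Every vertex of $L$ has degree at least $(1-(\lambda+1)\eps)k$.
\item For all $S'\subseteq S$ and all sets $U$ we have $|S'|\le(\lambda+1)|U\cap L|+e_F(S',L\sm U)/(\eps k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
An edge violating (i) can be deleted without changing the potential. Moving a vertex violating (ii) to $S$ increases the potential. If (iii) fails, then deleting $S'$ and moving $U\cap L$ to $S$ increases the potential.
\end{proof}

\subsection{Cutting the tree}

\begin{definition}[\bf Cut, shrub]
Call the two colour classes of $T$ class $A$ and class $B$, and let $W\subseteq V(T)$ contain the root. The components of $T-W$ are \emph{shrubs}. A shrub is an \emph{end shrub} if it has one neighbour in $W$, and is \emph{internal} otherwise. We call $W$ an \emph{$m$-cut} if all shrubs have at most $m$ vertices and all neighbours in $W$ of internal shrubs are in class $A$. A shrub is rooted at its top vertex. It is an \emph{$A$-shrub} or a \emph{$B$-shrub} according to the class of the parent of its root.
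\end{definition}

\begin{lemma}\label{lem:cut}
For $m\le k$ and a suitable naming of the classes, there is an $m$-cut $W$ with $|W|\le6k/m$ such that the $B$-shrubs contain at most half of the vertices that lie in end shrubs.
\end{lemma}

\begin{proof}
Repeatedly select a deepest vertex whose current subtree has more than $m$ vertices, and remove that subtree. The selected vertices and the root form a set $W_0$ of size at most $2k/m$, with shrubs of order at most $m$. Name the classes so that the end shrubs attached to class $B$ have no more vertices in total than those attached to class $A$.

Contracting the shrubs gives a tree, so at most $2|W_0|$ edges join $W_0$ to internal shrubs. Whenever such an edge has its $W_0$-end in class $B$, add its other end to the cut. This only subdivides internal shrubs, and all resulting pieces have their neighbours in class $A$.
\end{proof}

For a family of shrubs, let $p$ and $q$ be the numbers of vertices at even and at odd depth in their shrubs. Let $p'$ and $q'$ count those among them that are not leaves of $T$. Each non-leaf has a child, and only vertices at even depth can have a child in $W$. Therefore
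\begin{equation}\label{eq:pq}
q'\le\min\{p,q\},\qquad p'+q'\le2\min\{p,q\}+|W|.
\end{equation}

\section{Packing shrubs}\label{sec:pack}

In this section $(F,L)$ is a frame with $n$ vertices, $\Omega\ge1$, and $H=\{v:\deg_F(v)>\Omega k\}$. Neighbourhoods are taken in $F$ unless indicated otherwise.

\subsection{Weightings}

\begin{definition}[\bf Weighting]
A \emph{weighting} $x$ assigns a number $x(u,v)\in[0,\Omega/k]$ to each ordered pair of adjacent vertices of $F-H$, so that the sums $x^+(u)=\sum_vx(u,v)$ and $x^-(v)=\sum_ux(u,v)$ are at most $10$. All other pairs have weight $0$, and sets as arguments denote sums. A vertex $c$ \emph{sees} the amount $x^+(N(c))$. We call $x$ \emph{$\delta$-spread} if every $x^+(v)$ and every $x^-(v)$ is either $0$ or at least $\delta$.
\end{definition}

One should think of $x(u,v)$ as the rate at which $uv$ is used with a vertex of even depth on $u$ and a vertex of odd depth on $v$.

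\begin{definition}[\bf Pattern, load]
A \emph{pattern} is a rooted tree $\tau$ in which some childless vertices are marked. A \emph{copy} of $\tau$ is an embedding into $F$ of $\tau$ minus those marked vertices whose parent is mapped to $L$. Suppose that $\tau$ has $p$ vertices at even depth and $q$ at odd depth, of which $p'$ and $q'$ are unmarked. Its \emph{load} at $v$ is
\[
\load_x(\tau,v)=p\,x(v,S)+p'x(v,L)+q\,x(S,v)+q'x(L,v).
\]
A shrub is regarded as a pattern by marking the leaves of $T$. The load of a family of shrubs is the sum of their loads.
\end{definition}

The first lemma makes weightings spread. It also ensures that we can return from a shrub to the vertices that will host the cut.

\begin{lemma}\label{lem:clean}
Let $\theta,\nu\in(0,1)$, $d=\nu\theta/30$ and $\delta=d/(4\Omega)$. Let $F_0\subseteq F$ have at least $\theta kn$ edges, let $V(F_0)$ be partitioned into $C_A$ and a possibly empty set $C_B$, and let $x_A,x_B$ be weightings. Then there are a non-empty set $C\subseteq V(F_0)$ and $\delta$-spread weightings $\tilde x_i\le x_i$ such that, for $i\in\{A,B\}$,
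\begin{enumerate}[(i)]
\item $F_0[C]$ has minimum degree at least $dk$,
\item every $u$ with $\tilde x_i^+(u)>0$ has at least $dk$ neighbours in $C\cap C_i$, and
\item every $c\in C\cap C_i$ satisfies $\tilde x_i^+(N(c))\ge x_i^+(N(c))-\nu\deg_{F_0}(c)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with $C=V(F_0)$ and $\tilde x_i=x_i$, and apply the following operations for as long as possible.
\begin{enumerate}[(a)]
\item Delete from $C$ a vertex with fewer than $dk$ neighbours in $F_0[C]$.
\item If $u$ violates (ii), set $\tilde x_i(u,\cdot)$ to zero.
\item If $\tilde x_i^+(v)$ or $\tilde x_i^-(v)$ lies in $(0,\delta)$, set the weights in that sum to zero.
\item Delete from $C$ a vertex violating (iii).
\end{enumerate}
The \emph{loss} of $c\in C_i$ is the decrease of $\tilde x_i^+(N(c))$ while $c\in C$. Operation (b) occurs at most $2n$ times and causes total loss at most $10dk$ each time. Operation (c) removes weight at most $4\delta n$ altogether, all of it outside $H$. So it causes total loss at most $4\delta\Omega kn=dkn$. Hence the vertices deleted by (d) have total $F_0$-degree at most $21dkn/\nu$. Operation (a) destroys at most $dkn$ edges. Thus fewer than $\theta kn$ edges of $F_0$ are destroyed, and $C$ remains non-empty.
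\end{proof}

\subsection{The packing lemma}

\begin{lemma}\label{lem:pack}
Suppose that $1/\log k\ll\delta,\rho,1/m,1/\Omega$ and $r\le16^m$. For $1\le j\le r$, let $\tau_j$ be a pattern with at most $m$ vertices and an unmarked root, let $x_j$ be a $\delta$-spread weighting, and let $0\le n_j\le k$. Assume that
\[
\sum_jn_j\load_{x_j}(\tau_j,v)\le(1-2\rho)k\qquad\text{for all }v.
\]
Let $\mathcal Y$ be a family of vertex sets such that no vertex outside $H$ lies in more than $k^3$ of them. Then there are a set $R\supseteq H$ and pairwise disjoint copies of the patterns in $F-R$ such that
\begin{enumerate}[(i)]
\item in a copy of $\tau_j$, each unmarked vertex of even depth lies on a vertex $u$ with $x_j^+(u)>0$,
\item $|Y\cap R|\ge\frac\rho2\min\{|Y|,k\}$ for each $Y\in\mathcal Y$ with $|Y|\ge\delta k$, and
\item each $Y\in\mathcal Y$ with $x_j^+(Y)\ge k$ contains the roots of at least $n_j$ copies of $\tau_j$.
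\end{enumerate}
\end{lemma}

\begin{proof}
We label the vertices of $F$ randomly by vertices of the patterns, and then match consecutive label classes. Put $\omega=\delta\rho/(20m16^m)$, and note that $\omega\ge k^{-1/100}$.

\paragraph{Step 1: The labels.}
Let $t$ be a non-root vertex of $\tau_j$, with parent $t^*$. Put $w_t(u,v)=x_j(u,v)$ if $t$ has odd depth, and $w_t(u,v)=x_j(v,u)$ if it has even depth. As an exception, put $w_t(u,v)=0$ if $t$ is marked and $u\in L$. Let $f_t(v)=\sum_uw_t(u,v)$. For the root $t$ let $f_t=x_j^+$. Thus $f_t$ equals $x_j^+$ or $x_j^-$ for unmarked $t$, and $\sum_{t\in\tau_j}f_t(v)=\load_{x_j}(\tau_j,v)$.

For $v\notin H$ and $t\in\tau_j$ set
\[
\pi_t(v)=(1+\omega)^{\operatorname{depth}(t)}\Big(\frac{n_j}k+\omega\Big)\big(f_t(v)+\omega\mathbf 1_{t\text{ is marked}}\big).
\]
Summing over the vertices of all patterns gives $\sum_t\pi_t(v)\le(1+\omega)^m(1-2\rho+12mr\omega)\le1-\rho$. Independently, each $v\notin H$ receives label $t$ with probability $\pi_t(v)$, joins $R$ with probability $\rho$, and otherwise is left unused. All vertices of $H$ join $R$.

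\paragraph{Step 2: Concentration.}
Say that $u$ \emph{needs} a non-root vertex $t$ if $f_{t^*}(u)>0$ and either $t$ is unmarked or $u\in S$. In this case $\sum_vw_t(u,v)=f_{t^*}(u)$. Define
\[
g_t(u,v)=\frac{w_t(u,v)}{f_{t^*}(u)\,\pi_t(v)}
\]
when $w_t(u,v)>0$, and $g_t(u,v)=0$ otherwise. Spreadness gives $g_t\le\Omega/(\delta\omega^2k)\le k^{-0.9}$. We require that
\begin{equation}\label{eq:hall}
\sum_{v\text{ labelled }t}g_t(u,v)\ge1-\frac\omega4\ \text{ if $u$ needs $t$},\qquad
\sum_{u\text{ labelled }t^*}g_t(u,v)\le1-\frac\omega4\ \text{ for all }v.
\end{equation}
The first sum has expectation $1$, and the second has expectation at most $1/(1+\omega)$.

We also require (ii), and that each $Y$ as in (iii) has at least $n_j$ vertices labelled by the root of $\tau_j$. For (ii) we use only a subset of $Y$ of size $\min\{|Y|,k\}$. For (iii) we use only a minimal subset of $x_j^+$-weight at least $k$. It has at most $k/\delta+1$ elements, and its expected number of root labels is at least $n_j+\omega k$.

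By Chernoff's inequality, each requirement fails with probability at most $e^{-\sqrt k}$. Each depends on the choices of at most $k^2$ vertices, and each choice affects at most $k^4$ requirements. By the Lov\'asz Local Lemma (see \cite{AS}), some outcome satisfies all of them.

\paragraph{Step 3: The copies.}
By~\eqref{eq:hall}, Hall's condition holds from the vertices labelled $t^*$ that need $t$ to the vertices labelled $t$. Fix such a matching for every $t$. Following these matchings from each vertex with a root label produces the required disjoint copies.
\end{proof}

\subsection{The embedding lemma}

\begin{lemma}\label{lem:embed}
Suppose that $1/\log k\ll\rho,\theta,1/m,1/\Omega$. Let $F_0\subseteq F$ be bipartite with classes $C_A,C_B\subseteq\LL$ and at least $\theta kn$ edges. Let $W$ be an $m$-cut with $|W|\le\rho^2\theta k/100$. For $i\in\{A,B\}$, let $x_i$ be a weighting and $\cS_i$ a family of $i$-shrubs, where $\cS_A$ includes all internal shrubs. Assume that
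\begin{enumerate}[(a)]
\item each $c\in C_i$ sees at least $k+\rho\deg_{F_0}(c)$ in $x_i$, and
\item $\load_{x_A}(\cS_A,v)+\load_{x_B}(\cS_B,v)\le(1-2\rho)k$ for all $v$.
\end{enumerate}
Then the subtree spanned by $W$, $\cS_A$ and $\cS_B$ embeds in $F$, except for some leaves of $T$ whose parents are mapped to $\LL$. The vertices of $W$ in class $i$ are mapped to $C_i$, and the shrubs avoid $H$.
\end{lemma}

\begin{proof}
Omit all shrubs that consist of a single leaf of $T$. Apply Lemma~\ref{lem:clean} with $\nu=\rho$. Every $c\in C\cap C_i$ then sees at least $k$ in $\tilde x_i$. Group the shrubs of each $\cS_i$ by their isomorphism type as patterns. There are at most $2\cdot4^m2^m$ groups.

Apply Lemma~\ref{lem:pack} with one pattern for each group, taking $n_j$ to be the size of the group and $x_j$ to be the corresponding $\tilde x_i$. Let $\mathcal Y$ consist of the sets $N(u)$, $N_{F_0}(u)\cap C$ and $N(u)\cap C\cap C_A$.

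Embed from the root downwards, mapping $W$ into $C\cap R$. When we reach a shrub of group $j$, the image of its parent is adjacent to the roots of at least $n_j$ copies. One of these copies is unused, and we take it. When we reach a vertex of $W$ whose parent is in $W$, we use an edge of $F_0[C]$. If instead the parent is in a shrub, then the parent is an unmarked vertex of even depth in an $A$-shrub. Its image has at least $dk$ neighbours in $C\cap C_A$. In both cases there are at least $\rho dk/2>|W|$ candidates in $R$.
\end{proof}

\section{Rough structure of optimal frames}\label{sec:struct}

Throughout this section, $1/m\ll1/\Omega\ll\eps\ll\alpha$, and $(F,L)$ is a $(1-\alpha,\eps)$-optimal frame of positive potential with $n$ vertices. Thus $|S|<(1-\alpha)|L|$, and the vertices of $L$ have degree at least $(1-2\eps)k$. By Lemma~\ref{lem:frame}(i), the set $H$ is independent, its neighbours lie in $L$ and have degree at most $k$, and $|H|\le n/\Omega$.

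We first show that almost any vertex of $L$ can carry shrubs of total order slightly above $k/2$. This suffices for the $B$-shrubs, and lets us dispose of $H$. We then find vertices that can carry about $k$.

\subsection{A weighting for the $B$-shrubs}

\begin{lemma}\label{lem:y}
There are a weighting $y\le1/(\eps k)$ and a set $H'$ of at most $n/(\eps\Omega)$ vertices, each of degree at most $k$, such that
\begin{enumerate}[(i)]
\item $y^+(v)\le1$, $y(L,v)\le1$ and $y(S,v)\le2-\alpha$ for all $v$,
\item $y^+(u)\ge1-5\eps$ for all $u\notin H\cup H'$, and
\item any family of shrubs of total order $\ell$ has $y$-load at most $(2-\alpha/2)\ell$ at every vertex.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:frame}(iii) and the max-flow min-cut theorem, each vertex of $S$ can send weight $1$ to its neighbours so that each edge carries at most $1/(\eps k)$ and each vertex receives at most $2-\alpha$.

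Next let $X\subseteq L$ and $Y\subseteq V(F)$, and put $X'=X\sm Y$ and $Y'=Y\sm X$. An edge between $X'$ and $X\cap Y$ is counted in $e(X,V(F)\sm Y)$ from its end in $X\cap Y$. So Lemma~\ref{lem:greedy}(i) gives
\[
(1-2\eps)k|X'|\le e(X',Y')+e(X,V(F)\sm Y)\le\tfrac k2(|X'|+|Y'|)+e(X,V(F)\sm Y).
\]
Hence $(1-4\eps)|X|\le|Y|+\frac2ke(X,V(F)\sm Y)$. By max-flow min-cut again, each vertex of $L$ can send weight $1-4\eps$ so that each ordered pair carries at most $2/k$ and each vertex receives at most $1$.

Let $y$ be the sum of these two assignments, with the pairs meeting $H$ discarded. Let $H'$ consist of the vertices outside $H$ that lose more than $\eps$ in this way. They are neighbours of $H$, and $|H'|\le|H|/\eps$. This proves (i) and (ii). By~\eqref{eq:pq}, the load in (iii) is at most
\[
p+(2-\alpha)q+\min\{p,q\}\le(2-\alpha/2)(p+q).\qedhere
\]
\end{proof}

\subsection{Vertices of huge degree}

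\begin{lemma}\label{lem:huge}
Fewer than $5\eps kn$ edges of $F$ meet $H$.
\end{lemma}

\begin{proof}
Suppose not. Then at least $\eps n$ vertices have at least $4\eps k$ neighbours in $H$. So, for some $h\ge4\eps k$, at least $\eps^2n$ vertices of $L$ have between $h$ and $h+\eps k$ neighbours in $H$. Discard those that lie in $H'$ or have more than $\eps k$ neighbours in $H'$. There are at most $2n/(\eps^2\Omega)$ of these.

In the bipartite graph between the remaining vertices and $H$, repeatedly delete vertices of $H$ of degree less than $\sqrt\Omega k$, and vertices on the other side of degree less than $h-\eps k$. Deletions of the first kind destroy at most $kn/\sqrt\Omega$ edges. Hence there are at most $n/(\eps\sqrt\Omega)$ deletions of the second kind. We obtain a bipartite graph $F_0$ with classes $C_A\subseteq H$ and $C_B\subseteq L$, where $|C_B|\ge\eps^2n/2$ and $e(F_0)\ge\eps^3kn$. Lemma~\ref{lem:greedy}(i) shows that $h\le0.6k$.

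Take the cut $W$ from Lemma~\ref{lem:cut}. Set aside a maximal family of $B$-shrubs of total order at most $h-2\eps k$. The family $\cS_B$ of the other $B$-shrubs is empty or has total order at most $k/2-h+3\eps k$. Let $\cS_A$ consist of all $A$-shrubs, and put $\rho=\alpha/100$.

Let $x_A(u,v)=3\rho\,y(u,v)$ for $u\in C_B$, and $x_A(u,v)=0$ otherwise. Each $c\in C_A$ sees at least $2\rho\deg_{F_0}(c)\ge k+\rho\deg_{F_0}(c)$ in $x_A$, and the load of $\cS_A$ is at most $3\rho k$.

Each $c\in C_B$ has degree at most $k$ and sees at least $k-h-9\eps k$ in $y$. So it sees at least $(1+\rho)k$ in
\[
x_B=\frac{(1+\rho)k}{k-h-9\eps k}\,y .
\]
By Lemma~\ref{lem:y}(iii), the load of $\cS_B$ is zero or at most
\[
(1+\rho)\Big(1-\frac\alpha4\Big)\frac{k-2h+6\eps k}{k-h-9\eps k}\,k\le\Big(1-\frac\alpha5\Big)k.
\]
Hence Lemma~\ref{lem:embed} applies with $\theta=\eps^3$. It uses at most $|W|<\eps k$ vertices of $H$.

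The shrubs set aside can now be embedded greedily in $F_0$. Indeed, the vertices of $C_B$ have at least $h-\eps k$ neighbours in $C_A$, and those of $C_A$ have more than $k$ neighbours in $C_B$. This contradicts Fact~\ref{fact:leaves}.
\end{proof}

\subsection{Finding the structure}

The next lemma is a fractional form of the Gallai--Edmonds decomposition. The set $\XA$ plays the part of the set $\mathbb{XA}$ in the second paper of \cite{HKPSSS}.

\begin{lemma}\label{lem:GE}
Let $0\le\beta\le\alpha/20$. Put $b(v)=1$ on $L$ and $b(v)=1+\beta$ on $S$. There are a function $\mu:E(F-H)\to[0,1/(\eps k)]$ and a partition $V(F)\sm H=I\cup J\cup Q$ such that, with $\XA=L\cap(I\cup J)$,
\begin{enumerate}[(i)]
\item $\sum_{e\ni v}\mu(e)\le b(v)$ for all $v$, with equality on $J\cup Q$,
\item each edge of positive weight with one end in $Q$ has its other end in $I$,
\item at most $\eps kn$ edges join $I$ to $I\cup J$,
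\item all the weight at $S\cap(J\cup Q)$ goes to $\XA$, and so $(1+\beta)|S\cap(J\cup Q)|\le|\XA|$, and
\item $|\XA|+|L\cap I|\ge|S\cap J|+2\alpha n/5$, and so $|\XA|\ge\alpha n/5$.
\end{enumerate}
\end{lemma}

\begin{proof}
Maximize $\sum_e\mu(e)$ subject to $0\le\mu\le1/(\eps k)$ and the inequalities in (i). Take an optimal dual solution, and let $z_v\ge0$ be the variable of the vertex $v$. Complementary slackness gives three facts:
\begin{itemize}
\item equality holds at $v$ if $z_v>0$;
\item $z_u+z_v\le1$ if $\mu(uv)>0$;
\item $\mu(uv)=1/(\eps k)$ if $z_u+z_v<1$.
\end{itemize}
Let $I$, $J$ and $Q$ be the sets where $z<\frac12$, $z=\frac12$ and $z>\frac12$. Then (i) and (ii) hold, and so does (iii), since $\sum_e\mu(e)\le n$. Part (iv) follows from (ii) and the independence of $S$.

By (i) and (ii), $|L\cap Q|\le(1+\beta)|S\cap I|+|L\cap I|$. Therefore
\[
|\XA|+|L\cap I|\ge|L|-|H|-(1+\beta)|S|+|S\cap J|\ge(\alpha-\beta)\frac n2-\frac n\Omega+|S\cap J|,
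\]
which gives (v).
\end{proof}

Call an edge \emph{exceptional} if it meets $H\cup H'$ or joins $I$ to $I\cup J$. There are at most $7\eps kn$ such edges. Every non-exceptional edge at a vertex of $I\cup J$ leads to $J\cup Q$.

Later we sometimes declare further edges exceptional. When the bound on their total number is $\xi kn$, we call $v$ \emph{typical} if at most $\sqrt\xi\deg(v)$ edges at $v$ are exceptional. The atypical vertices then have total degree at most $2\sqrt\xi kn$.

\section{Trees with many leaves}\label{sec:many}

For trees with many leaves, the omitted leaves and the parameter $\beta$ together supply the room that Theorem~\ref{thm:old} takes from the degrees. The two cases below correspond to the two configurations of Piguet and Stein \cite{PS12}.

\begin{lemma}\label{lem:many}
If $1/\log k\ll\gamma\le\alpha$, then $T$ has fewer than $\gamma k$ leaves.
\end{lemma}

\begin{proof}
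Suppose not. Choose
\[
1/m\ll1/\Omega\ll\eps\ll\vartheta\ll\beta\ll\gamma,\qquad\rho=\alpha\beta/50.
\]
Since $\Phi_{1-\alpha,\eps}(G,\LL)>0$, there is a frame $(F,L)$ as in Section~\ref{sec:struct}. Apply Lemmas~\ref{lem:cut}, \ref{lem:y} and~\ref{lem:GE}. Note that $(1+3\rho)(1-5\rho)\le1-2\rho$.

\paragraph{Case 1: $\XA$ spans at least $\vartheta kn$ edges.}
The typical vertices of $\XA$ span a bipartite graph $F_0$ with at least $\vartheta kn/3$ edges. Put $x(u,v)=\mu(uv)/b(u)$. Then $x^+=1$ on $J\cup Q$. So each vertex $c$ of $F_0$ sees at least $(1+2\rho)\deg(c)\ge k+\rho\deg(c)$ in $(1+3\rho)x$.

Let $p,q,p',q'$ refer to the family of all shrubs. Its $x$-load at a vertex of $S$ is at most
\[
(1+\beta)(p'+q')\le(1+\beta)(k+1-\gamma k)\le(1-5\rho)k.
\]
Now let $v\in L$, and suppose that $v$ sends $\mu$-weight $t$ to $L$. Then the load at $v$ is at most
\[
t(p'+q')+(1-t)\Big(p+\frac q{1+\beta}\Big).
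\]
By Lemma~\ref{lem:greedy}(ii) and~\eqref{eq:pq} we have $q\ge\alpha k/5$, so this too is at most $(1-5\rho)k$. Lemma~\ref{lem:embed}, with $x_A=x_B=(1+3\rho)x$ and all shrubs, now contradicts Fact~\ref{fact:leaves}.

\paragraph{Case 2: $\XA$ spans fewer than $\vartheta kn$ edges.}
Declare these edges exceptional too, so that there are at most $2\vartheta kn$ exceptional edges. Every non-exceptional edge at $\XA$ now leads to $P:=Q\cup(S\cap J)$. Lemmas~\ref{lem:greedy}(i) and~\ref{lem:GE}(iv) give
\[
e(\XA,S\cap P)\le\frac k2\Big(1+\frac1{1+\beta}\Big)|\XA|\le\Big(1-\frac\beta3\Big)k|\XA|.
\]
Hence $e(\XA,L\cap Q)\ge(\beta/3-2\eps)k|\XA|-4\vartheta kn\ge\alpha\beta kn/20$. Let $C_A$ and $C_B$ be the sets of typical vertices in $\XA$ and in $L\cap Q$. The bipartite graph $F_0$ between them has at least $\rho kn$ edges.

We first embed everything except the end $A$-shrubs. Put $x_A(u,v)=(1+3\rho)\mu(uv)/b(u)$ for $u\in P$, and $x_A(u,v)=0$ otherwise. Put $x_B=(1+3\rho)y$. As in Case~1, condition (a) of Lemma~\ref{lem:embed} holds.

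Let $p,q$ refer to the internal shrubs, and let $\ell$ be the total order of the end shrubs. All weight of $x_A$ goes from $P$ to its complement, and the $B$-shrubs have total order at most $\ell/2$. So the combined load of the internal shrubs and the $B$-shrubs is at most $1+3\rho$ times
\[
(1+\beta)\max\{p,q\}+\Big(1-\frac\alpha4\Big)\ell\le(1+\beta)k-\min\{p,q\}-\frac{\alpha\ell}4 .
\]
Lemma~\ref{lem:greedy}(ii) and~\eqref{eq:pq} give $2\min\{p,q\}+\ell\ge2\alpha k/5$. So the right-hand side is at most $(1+\beta-\alpha^2/10)k\le(1-5\rho)k$, and condition (b) holds.

Before applying the lemma we enlarge $W$. Add whole shrubs to $W$, in decreasing order of their proportion of leaves of $T$, until at least $\rho^3k/400$ vertices have been added. The shrubs contain at least $\gamma k/2$ leaves in total, so at least $\gamma\rho^3k/800$ leaves are added. The result is an $m$-cut of size at most $\rho^3k/100$, and the loads have not increased.

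Apply Lemma~\ref{lem:embed} with $\theta=\rho$. Then remove from the embedding all leaves of $T$ that lie in the cut. Their parents are mapped to $L$. Even after all remaining shrubs are added, the embedding will use at most $(1-s)k$ vertices, where $s=\gamma\rho^3/1000$. The next claim therefore lets us add the remaining end $A$-shrubs greedily, one at a time, contradicting Fact~\ref{fact:leaves}.

\begin{claim}
Let $U\subseteq V(F)$ with $|U|\le(1-s)k$, and let $c\in C_A$. Then $c$ has a neighbour in a subgraph of $F-U$ of minimum degree at least $m$.
\end{claim}

To prove the claim, repeatedly delete from $F-U$ a vertex with fewer than $m$ remaining neighbours. Let $D$ be the set of deleted vertices, and put $D_L=D\cap L$ and $D_S=D\cap S$. The set $D$ spans at most $m|D|$ edges.

A vertex of $D_L$ has at least $sk/2$ neighbours outside $U$, so at least $sk/3$ of its neighbours were deleted before it. Thus $|D_L|\le3m|D|/(sk)$. A vertex of $D_S$ has fewer than $m$ neighbours outside $U\cup D_L$, so Lemma~\ref{lem:frame}(iii) gives $|D_S|\le3|U|+3|D_L|$. Together these imply $|D|\le4k$ and $|D_L|\le12m/s$.

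Each vertex of $D_S\cap P$ sends $\mu$-weight at least $1+\beta-m/(\eps k)\ge1$ to $\XA\cap(U\cup D_L)$. Hence $|D_S\cap P|\le|U\cap\XA|+|D_L|$. As $P$ and $\XA$ are disjoint,
\[
|P\cap(U\cup D)|\le|U|+2|D_L|<(1-s/2)k.
\]
But $c$ is typical, so it has at least $(1-s/2)k$ neighbours in $P$. One of them survives, which proves the claim and the lemma.
\end{proof}

\section{Trees with few leaves}\label{sec:few}

We now fix new constants
\[
\gamma\ll1/m\ll1/\Omega\ll\eps\ll\zeta\ll\eta\ll\alpha,\qquad\sigma=\alpha/20,
\]
with $m$ odd. By Lemma~\ref{lem:many}, $T$ has fewer than $\gamma k$ leaves. Consequently its maximum degree is less than $\gamma k$, and at most $2\gamma k$ vertices do not have exactly one child. Also, at most $2\gamma k$ vertices have degree other than two, and their degrees sum to at most $4\gamma k$.

We show that every frame of positive potential contains a near-extremal piece. We then show that such pieces can be removed indefinitely, which is absurd.

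\begin{definition}[\bf Block]
A \emph{block} is a pair $(X,Z)$ with $X\subseteq Z\cap\LL$ and $Z\subseteq V(G)$ such that
\begin{itemize}
\item $|X|\ge(\frac12+\sigma)k$ and $(1-\eta)k\le|Z|\le(1+\eta)k$,
\item each vertex of $X$ is adjacent in $G$ to all but at most $\eta k$ vertices of $Z$, and
\item each vertex of $Z$ is adjacent in $G$ to all but at most $\eta k$ vertices of $X$.
\end{itemize}
\end{definition}

\subsection{Finding a block}

\begin{lemma}\label{lem:block}
If $\Phi_{1-\alpha,\eps}(F,L)>0$, then there is a block $(X,Z)$ with $X\subseteq L$ and $Z\subseteq V(F)$.
\end{lemma}

\begin{proof}
We may assume that the frame is optimal. Apply Lemma~\ref{lem:GE} with $\beta=0$. Let $x(u,v)$ be $\mu(uv)$ for $u\in J$, $2\mu(uv)$ for $u\in Q$, and $0$ for $u\in I$. Then $x^+=1$ on $J$, $x^+=2$ on $Q$, and $x^++x^-\le2$ everywhere. Call an edge $uv$ of $F-H$ \emph{rich} if $x^+(N(u)\cup N(v))\ge(1+\zeta)k$.

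\paragraph{Step 1: Fewer than $\eps kn$ edges are rich.}
Suppose otherwise. Apply Lemma~\ref{lem:clean} to the graph $F_0$ of rich edges, with $C_B=\emptyset$, $\theta=\eps$, $\nu=\zeta/(6\Omega)$ and $x_A=x/(1+\zeta/2)$. Every edge $uv$ of $F_0[C]$ then satisfies $\tilde x_A^+(N(u)\cup N(v))\ge k$.

Apply Lemma~\ref{lem:pack} with $\rho=\zeta/8$ and a single pattern, the unmarked path on $m$ vertices rooted at an end. Take $x_1=\tilde x_A$ and $n_1=k/m$. The total load is at most $k(1+1/m)/(1+\zeta/2)\le(1-2\rho)k$. Let $\mathcal Y$ consist of the sets $N(u)\cup N(v)$ for $uv\in E(F_0[C])$, and the sets $N_{F_0}(u)\cap C$ and $N(u)\cap C$.

Embed $T$ from the root downwards, keeping every vertex with an unembedded child in $C\cap R$. Suppose that such a vertex lies on $u$, and let $t_1$ be an unembedded child. Choose an unused $v\in C\cap R$ with $uv\in E(F_0)$.

If $t_1$ starts a descending path $t_1,\dots,t_{m+1}$ of vertices with exactly one child, we use a copy of the pattern. Fewer than $k/m$ copies have been used, so an unused copy has its root in $N(u)\cup N(v)$. Continue the path along this copy, passing through $v$ first if necessary. Since $m$ is odd, the last vertex of the copy has at least $dk$ neighbours in $C$, and we map the next vertex to an unused one in $R$. If $t_1$ starts no such path, we simply map it to $v$.

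This uses at most $1+2k/m+2(m+1)\gamma k<\rho dk/2$ vertices of $R$, so all the choices are possible. Thus $T\subseteq G$, a contradiction.

\paragraph{Step 2: Nested neighbourhoods.}
Declare the rich edges exceptional too, so that there are at most $8\eps kn$ exceptional edges. Let $v\in I\cup J$ be typical and not isolated. It has a non-exceptional edge, so $x^+(N(v))<(1+\zeta)k$. Each non-exceptional edge at $v$ contributes at least $1$ to this sum. Hence $\deg(v)\le(1+2\zeta)k$, and at most $\zeta k/4$ edges at $v$ are exceptional.

A typical $c\in\XA$ has at least $(1-\zeta/4)k$ non-exceptional edges, so at most $5\zeta k/4$ of them lead to $Q$. In particular $c\in J$. Thus $L\cap I$ consists of atypical vertices.

Let $\XA'$ be the set of typical vertices of $\XA$ with at most $\zeta k$ atypical neighbours. The atypical vertices have total degree at most $6\sqrt\eps kn$. So Lemma~\ref{lem:GE}(v) gives
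\begin{equation}\label{eq:surplus}
|\XA'|\ge|S\cap J|+\alpha n/3 .
\end{equation}
A neighbour $v$ of $c\in\XA'$ is \emph{close} to $c$ if $v\in J$, $v$ is typical and $cv$ is not exceptional. All but at most $3\zeta k$ neighbours of $c$ are close. For a close neighbour $v$, the edge $cv$ is not rich, so $x^+(N(v)\sm N(c))\le5\zeta k/4$. Therefore
\begin{equation}\label{eq:nested}
|N(v)\sm N(c)|\le2\zeta k .
\end{equation}

\paragraph{Step 3: The block.}
Suppose that every $c\in\XA'$ has fewer than $(\frac12+2\sigma)k$ close neighbours in $L$. Then each has at least $(\frac12-3\sigma)k$ close neighbours in $S$. Such a neighbour $v$ has $N(v)\subseteq L$, so~\eqref{eq:nested} gives $\deg(v)\le(\frac12+3\sigma)k$. Double counting yields
\[
(\tfrac12-3\sigma)|\XA'|\le(\tfrac12+3\sigma)|S\cap J|.
\]
Thus $|\XA'|-|S\cap J|\le6\sigma n=0.3\alpha n$, contrary to~\eqref{eq:surplus}.

So some $c\in\XA'$ has a set $X_0\subseteq L$ of at least $(\frac12+2\sigma)k$ close neighbours. By~\eqref{eq:nested}, each vertex of $X_0$ misses at most $5\zeta k$ vertices of $Z_0=N(c)$. Hence at most $6\zeta k/\eta\le\eta k/2$ vertices of $Z_0$ miss more than $\eta k$ vertices of $X_0$. Deleting these from both sets gives a block.
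\end{proof}

\subsection{Embedding into a block}

A block accommodates $T$ as soon as it has enough vertices for the part still to be embedded.

\begin{lemma}\label{lem:extend}
Let $(X,Z)$ be a block, and let $T_0\subseteq V(T)$ with $|T_0|\le15\eta k$. Suppose that $T[T_0]$ is embedded in $G$. Suppose also that whenever $t\in T_0$ has a neighbour $t'\notin T_0$, the vertex $t$ is mapped to $X$ and $t'$ has degree two. Let $a$ be the number of vertices of $T_0$ mapped outside $Z$, and let $\ell$ be the number of leaves of $T$ outside $T_0$. Then $|Z|+a+\ell\le k$.
\end{lemma}

\begin{proof}
Suppose that $|Z|+a+\ell\ge k+1$. Consider the vertices $t$ such that $t$ and all its neighbours have degree two and lie outside $T_0$. There are at least $k-46\eta k$ of them, so they include an independent set $M$ with $|M|\ge k/2-23\eta k$.

Embed the non-leaves outside $T_0\cup M$ greedily into $X$, in order of depth. Each has at most two neighbours embedded before it, and these lie in $X$. At most $k/2+24\eta k$ vertices are ever used. As $\eta\ll\sigma$, an unused common neighbour in $X$ always exists.

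Let $Z'$ be the set of unused vertices of $Z$. Our assumption gives $|Z'|\ge|M|$. Call $t\in M$ and $z\in Z'$ \emph{compatible} if $z$ is adjacent to the images of both neighbours of $t$. Each $t$ is incompatible with at most $2\eta k$ vertices $z$. Each $z$ is incompatible with at most $2\eta k$ vertices $t$, because the neighbours of $M$ have degree two.

Hall's condition follows. A non-empty subset of $M$ of size at most $2\eta k$ has at least $|Z'|-2\eta k$ compatible vertices, and for a larger subset every vertex of $Z'$ is compatible with some member. So $M$ can be embedded in $Z'$. Only leaves with parents in $X$ are now missing, contradicting Fact~\ref{fact:leaves}.
\end{proof}

\subsection{Removing blocks}

To control the surroundings of a block we use a second frame, which contains almost all of $\LL$. Put $K=10/\alpha$, and let $(F^*,L^*)$ be a $(K,\eps^2)$-optimal subframe of $(G,\LL)$ with at least the same potential. Write
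\[
V^*=V(F^*),\qquad S^*=V^*\sm L^*,\qquad O=V(G)\sm V^* .
\]
We have $\Phi_{K,\eps^2}(F^*,L^*)\ge K|\LL|-v(G)$. Hence $|L^*|\ge|\LL|-v(G)/K$, and the total degree deficit of $L^*$ is at most $\eps^2k\,v(G)$. It follows that
\begin{equation}\label{eq:start}
\Phi_{1-\alpha,\eps}(F^*,L^*)\ge(2-\alpha)|L^*|-|V^*|-\eps\,v(G)\ge\alpha\,v(G)+|O| .
\end{equation}
The next lemma says that a block is almost separated from the rest of $V^*$, and that many vertices of $O$ can be charged to it.

\begin{lemma}\label{lem:separate}
For every block $(X,Z)$ with $Z\subseteq V^*$ there are sets $Y\subseteq V(G)$ and $O_Z\subseteq O$, with $|Y|\le3\sqrt\eta k$ and $|O_Z|\ge1.4k$, such that
\begin{enumerate}[(i)]
\item no edge of $G$ joins $Z\sm Y$ to $V^*\sm(Z\cup Y)$, and
\item each vertex of $O_Z$ has a neighbour in $X$ and no neighbour in $V^*\sm(Z\cup Y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A \emph{cherry} is a path of length two in $G$ whose ends are in $Z$ and whose centre is not. An \emph{exit} is a path of length one or two in $G$ from $Z$ to $V^*\sm Z$ whose middle vertex, if any, is in $O$. Fix a maximal family of disjoint cherries, and let $a$ be its size. By maximality, each vertex outside $Z$ other than a centre has at most one neighbour in $Z$ outside these cherries.

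\paragraph{Step 1: We have $|Z|+a\le k-2$.}
Otherwise take $a'=\max\{0,k-1-|Z|\}\le\eta k$ of the cherries. Extend them at both ends to disjoint paths on five vertices with ends in $X$. In $T$, choose $a'$ disjoint paths, each consisting of seven vertices of degree two. Map their middle five vertices onto the extended cherries. Since $T$ has at least two leaves, this contradicts Lemma~\ref{lem:extend}. In particular, $a\le\eta k$.

\paragraph{Step 2: There are fewer than $\sqrt\eta k$ disjoint exits.}
Suppose otherwise. Call a vertex of $T$ \emph{small} if its subtree has at most $10\eta k$ vertices. Call it \emph{plain} if it and its descendants within distance three each have exactly one child. At most $8\gamma k$ vertices are not plain. A deepest non-small vertex has at least $10\eta k-1$ small descendants, so at least $9\eta k$ vertices are small and plain.

The subtrees of the topmost small plain vertices are disjoint and contain all small plain vertices. Select some of these subtrees with total order between $5\eta k$ and $15\eta k$. Each contains a leaf, so we select at most $\gamma k$. Let $T_0$ be their union with the top vertices removed. We shall embed $T[T_0]$ almost entirely outside $Z$.

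At any moment, let $U$ consist of the vertices used so far and the vertices of the cherries. Then $|U|\le18\eta k$. Call a vertex of $S^*\sm(Z\cup U)$ \emph{blocked} if it has fewer than $\eps^2k/2$ neighbours in $L^*\sm(Z\cup U)$, in the graph $F^*$. It has at most one neighbour in $Z\sm U$. So Lemma~\ref{lem:frame}(iii) shows that at most $4(K+1)|U|$ vertices are blocked. Altogether, fewer than $\sqrt\eta k$ vertices are blocked or in $U$.

Let $t_1,t_2,\dots$ be the initial path of a selected subtree, with top vertex $t_1$. Choose an exit avoiding $U$ and the blocked vertices. Map $t_3$ to its first vertex, map $t_2$ to an unused neighbour of that vertex in $X$, and continue along the exit. Complete the subtree inside $V^*\sm Z$ by two rules.
\begin{itemize}
\item When a vertex is placed on an unblocked vertex of $S^*$, immediately place all its children in $L^*\sm(Z\cup U)$. This is possible since $\gamma<\eps^2/2$.
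\item When a vertex placed in $L^*$ has an unembedded child, place that child on an unblocked neighbour in $V^*\sm(Z\cup U)$. This is possible since the image has degree at least $0.9k$ in $F^*$ and has at most one neighbour in $Z\sm U$.
\end{itemize}
In the end at least $5\eta k-3\gamma k\ge k+1-|Z|$ vertices of $T_0$ lie outside $Z$. This contradicts Lemma~\ref{lem:extend}.

\paragraph{Step 3: The sets $Y$ and $O_Z$.}
Let $Y$ be the vertex set of a maximal family of disjoint exits. Then $|Y|\le3\sqrt\eta k$ and (i) holds. Let $X'$ consist of the vertices of $X$ outside $Y$ and outside the cherries, so that $|X'|\ge k/2$.

Each vertex of $X'$ has degree at least $k$ in $G$. By Step~1, it has at least $k-(|Z|-1)-a\ge3$ neighbours outside $Z$ that are not centres. These neighbours are different for different vertices of $X'$. Let $O_Z$ consist of those not in $Y$, so that $|O_Z|\ge3k/2-|Y|\ge1.4k$. Every exit meets $Y$. Hence $O_Z\subseteq O$, and (ii) holds.
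\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Start with the frame $(F^*,L^*)$. While the current frame $(F,L)$ has $\Phi_{1-\alpha,\eps}(F,L)>0$, take a block $(X,Z)$ from Lemma~\ref{lem:block}, and take $Y$ and $O_Z$ from Lemma~\ref{lem:separate}. Delete $Z\sm Y$ from the frame and move $Y\cap L$ to $S$. By Lemma~\ref{lem:separate}(i), no vertex remaining in $L$ loses a neighbour. So the potential drops by at most $|Z|+2|Y|\le1.1k$.

The sets $O_Z$ from different rounds are disjoint. Indeed, in any later round the set $X$ lies in $V^*$ and avoids the present $Z\cup Y$, so Lemma~\ref{lem:separate}(ii) applies. After $j$ rounds we therefore have $|O|\ge1.4jk$. By~\eqref{eq:start}, the potential is then still at least
\[
\alpha\,v(G)+|O|-1.1jk>0 .
\]
So the process never stops. But $|O|\ge1.4jk$ cannot hold for all $j$. This contradiction shows that there is no counterexample.
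\end{proof}

\begin{thebibliography}{99}
\bibitem{AKS} M.~Ajtai, J.~Koml\'os and E.~Szemer\'edi. On a conjecture of Loebl. In \emph{Graph Theory, Combinatorics, and Algorithms}, Wiley, 1995.
\bibitem{AS} N.~Alon and J.~Spencer. \emph{The Probabilistic Method}. Fourth edition, Wiley, 2016.
\bibitem{BLW} C.~Bazgan, H.~Li and M.~Wo\'zniak. On the Loebl--Koml\'os--S\'os conjecture. \emph{J. Graph Theory} 34 (2000).
\bibitem{Cooley} O.~Cooley. Proof of the Loebl--Koml\'os--S\'os conjecture for large, dense graphs. \emph{Discrete Math.} 309 (2009).
\bibitem{DPRS} A.~Davoodi, D.~Piguet, H.~\v Rada and N.~Sanhueza-Matamala. The asymptotic version of the Erd\H os--S\'os conjecture and beyond. arXiv:2603.17755.
\bibitem{EFLS} P.~Erd\H os, Z.~F\"uredi, M.~Loebl and V.~T.~S\'os. Discrepancy of trees. \emph{Studia Sci. Math. Hungar.} 30 (1995).
\bibitem{HKPSSS} J.~Hladk\'y, J.~Koml\'os, D.~Piguet, M.~Simonovits, M.~Stein and E.~Szemer\'edi. The approximate Loebl--Koml\'os--S\'os Conjecture I--IV. \emph{SIAM J. Discrete Math.} 31 (2017).
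\bibitem{HP} J.~Hladk\'y and D.~Piguet. Loebl--Koml\'os--S\'os Conjecture: dense case. \emph{J. Combin. Theory Ser. B} 116 (2016).
\bibitem{KPR} T.~Klimo\v sov\'a, D.~Piguet and V.~Rozho\v n. A version of the Loebl--Koml\'os--S\'os conjecture for skewed trees. arXiv:1802.00679.
\bibitem{Kri} M.~Krivelevich. Embedding spanning trees in random graphs. \emph{SIAM J. Discrete Math.} 24 (2010).
\bibitem{PS08} D.~Piguet and M.~Stein. The Loebl--Koml\'os--S\'os conjecture for trees of diameter 5 and for certain caterpillars. arXiv:0712.3382.
\bibitem{PS12} D.~Piguet and M.~Stein. An approximate version of the Loebl--Koml\'os--S\'os conjecture. \emph{J. Combin. Theory Ser. B} 102 (2012).
\bibitem{Pok} A.~Pokrovskiy. Hyperstability in the Erd\H os--S\'os Conjecture. arXiv:2409.15191.
\bibitem{RS} O.~Riordan and A.~Scott. A short proof of the Erd\H os--S\'os Conjecture. arXiv:2609.15893.
\bibitem{Wood} D.~R.~Wood. The Erd\H os--S\'os Theorem. arXiv:2609.17877.
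\bibitem{Zhao} Y.~Zhao. Proof of the $(n/2-n/2-n/2)$ conjecture for large $n$. \emph{Electron. J. Combin.} 18 (2011).
\end{thebibliography}

\end{document}
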